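\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
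\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}

\title{Purity for torsors under semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\baselineskip 16pt

\begin{abstract}
A torsor over the function field of a smooth variety is called unramified if it extends over every point of codimension one, and purity is the statement that every unramified torsor extends over the whole variety. Purity is vacuous for special groups. Antieau and Williams, who disproved it for $\PGL_p$, conjectured that it fails on some smooth affine variety for every non-special semisimple group. This paper proves the conjecture over an arbitrary field, by applying Steenrod operations and the integrality of the Chern character to the bundles associated with a representation.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple group over a field $k$, and let $X$ be a smooth $k$-variety with function field $K$, where a variety is an integral separated scheme of finite type. A $G$-torsor over $K$ is said to extend over $X$, or over a local ring of $X$, if it is isomorphic to the generic fiber of a $G$-torsor defined there. One says that purity holds for $G$ on $X$ if the inclusion
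$$\mathrm{Im}\{H^1(X,G)\to H^1(K,G)\}\subset\bigcap_{x\in X^{(1)}}\mathrm{Im}\{H^1(\cO_{X,x},G)\to H^1(K,G)\}$$
is an equality, where $X^{(1)}$ is the set of points of codimension one. Colliot-Th\'el\`ene and Sansuc \cite[Section 6]{CS} proved purity in dimension $\le 2$ and asked whether it holds in general. The same question for a regular local ring is a separate problem, with many positive results, for which we refer to \cite{C,EKW}. Recall that $G$ is special if $H^1(L,G)$ is a point for every field extension $L/k$, in which case purity is trivially true. Over an algebraically closed field, the special semisimple groups are the products of the groups $\SL_n$ and $\Sp_{2n}$ \cite{G1}. The purpose of this paper is to show that, over any field, no non-special semisimple group satisfies purity.

The closest earlier result is the following, where the case $p=2$ is in \cite{AW1}.

\begin{theorem}
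[Antieau and Williams \cite{AW1,AW2}]
\label{AW}
For each prime $p$, there is a smooth affine complex variety of dimension $2p+2$ on which purity fails for $\PGL_p$.
\end{theorem}

In the introduction of \cite{AW2}, it is conjectured that for every non-special semisimple $k$-group, purity fails on some smooth affine $k$-variety. The proof of Theorem \ref{AW} uses the Brauer class of a torsor and the low dimensional homotopy groups of $B\PGL_p$. A torsor under a simply connected group has no such Brauer class, and we know of no earlier example for a simply connected group. Our result proves the conjecture in a slightly stronger form.

\begin{theorem}
\label{main}
Let $G$ be a non-special semisimple group over a field $k$. There are a smooth affine $k$-variety $X$ and a $G$-torsor over $k(X)$ which extends over every local ring of $X$ but does not extend over $X$. Thus purity holds for a semisimple group on all smooth affine $k$-varieties if and only if the group is special.
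\end{theorem}

\begin{remark}
For $G=\PGL_n$ ($n\ge 2$), $\mathrm{G}_2$ and $\mathrm{F}_4$, this gives, in every characteristic, a central simple algebra of degree $n$, an octonion algebra and an Albert algebra which extend Zariski locally but not globally. If $G$ is split, for instance if $k$ is algebraically closed, then our $X$ is geometrically integral. For non-split $G$, the proof may enlarge the field of constants. We do not try to make $\dim X$ small, and for $\PGL_p$ it is much larger than in Theorem \ref{AW}.
\end{remark}

The method comes from the work of Hasui, Kishimoto, Miyauchi, and Ohsita \cite{HKMO} on Samelson products, which builds on that of Hamanaka and Kono \cite{HK}. A Samelson product vanishes exactly when a certain $G$-bundle extends from a wedge to a product. In \cite{HKMO}, this extension problem is first tested by Steenrod operations on characteristic classes. The cases that survive are sent to $K$-theory by a representation, and are decided by comparing its Chern classes with a lattice of Chern characters coming from the homology generating subcomplex of the group. Purity is also an extension problem for $G$-bundles, and we apply the same two tests to it. The variety is an algebraic approximation of the classifying space of an auxiliary group $H$ of large rank, as in the following table, where $D$ is a division algebra of prime degree $p$ over an extension of $k$. The use of such approximations and of the group $\SL_N/\mu_p$ for purity is due to Antieau and Williams.

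\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
$G$&$H$&obstruction\\\hline
not simply connected&$\SL_N/\mu_p$&Steenrod operations\\
simply connected&$\SL_{N/p}(D)$&Chern character
\end{tabular}
\end{center}

There are three steps. In Sections 2 and 3, we find small subgroups of type A in $G$ and set up the approximations. In Section 4, we treat the groups which are not simply connected: an extension would have a top Chern class which is non-zero mod $p$, and Steenrod operations forbid this. In Sections 5 and 6, we treat the simply connected groups, for which a mod $p$ calculation is not enough. There the generic torsor fixes the exact power of $p$ dividing the second Chern class of the bundle associated with an extension, while the Chern character forces a higher power.

\section{Subgroups of non-special groups}

Let us call a pair $(X,E)$ a counterexample for $G$ if $X$ is a smooth affine variety over the base field and $E$ is a $G$-torsor over its function field which extends over every local ring of $X$ but not over $X$. If a direct factor of $G$ has a counterexample, then clearly so does $G$. We may also enlarge the base field.

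\begin{lemma}
\label{spread}
Let $F/k$ be a finitely generated separable extension. If $G_F$ has a counterexample, then so does $G$.
\end{lemma}

\begin{proof}
Let $(X,E)$ be a counterexample for $G_F$. Then $X$ is covered by finitely many open sets $X_i$ over which $E$ extends. Take a smooth affine $k$-variety $B$ with $k(B)=F$ and a smooth affine morphism $\mathcal{X}\to B$ with generic fiber $X$. Then $\mathcal{X}$ is a smooth affine $k$-variety with the same function field as $X$. After shrinking $B$, each $X_i$ is the generic fiber of an open set $\mathcal{X}_i\subset\mathcal{X}$ over which $E$ extends. The image of $\mathcal{X}-\bigcup_i\mathcal{X}_i$ in $B$ is constructible and misses the generic point, so we may shrink $B$ again to make it empty. An extension of $E$ over $\mathcal{X}$ would restrict to one over $X$. Thus $(\mathcal{X},E)$ is a counterexample.
\end{proof}

Note that $\mathcal{X}$ is geometrically integral if $X$ is and $F/k$ is purely transcendental. The next lemma is well known for compact Lie groups (cf.\ \cite[Section 3]{BFM}).

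\begin{lemma}
\label{Levi}
Let $\widetilde{G}$ be a split simply connected semisimple group with a central subgroup $\mu_p$, where $p$ is a prime. There are a subgroup $(\SL_p)^s\subset\widetilde{G}$ and $b_1,\ldots,b_s\in\{1,\ldots,p-1\}$ such that the inclusion of $\mu_p$ is given by $\zeta\mapsto(\zeta^{b_1},\ldots,\zeta^{b_s})\in(\SL_p)^s$.
\end{lemma}

\begin{proof}
The simple coroots $\alpha_i^\vee$ identify a split maximal torus with a product of copies of $\Gm$, whose coordinates are the fundamental weights $\omega_i$. Let $J$ be the set of $i$ such that $\omega_i$ is non-trivial on $\mu_p$, and let $L$ be the subgroup generated by the root groups of $\pm\alpha_i$ for $i\in J$. Then $L$ is simply connected, its maximal torus $\prod_{i\in J}\alpha_i^\vee(\Gm)$ contains $\mu_p$, and its fundamental weights are the restrictions of $\omega_i$ for $i\in J$. Roots are trivial on $\mu_p$, so no fundamental weight of $L$ is a root. In every irreducible root system not of type A, the highest short root is a fundamental weight. Hence $L=\SL_{r_1}\times\cdots\times\SL_{r_s}$, and $\mu_p$ maps non-trivially to the center of each factor, so that $p\mid r_j$. If $r_j>p$, the $p$-th fundamental weight of $\SL_{r_j}$ is trivial on $\mu_p$. Thus $r_j=p$ for all $j$.
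\end{proof}

For an absolutely simple simply connected group $G$, let $q_G$ be the Weyl invariant quadratic form on the geometric cocharacter lattice which takes the value $1$ on short coroots. The Dynkin index $d(f)$ of a homomorphism $f\colon G\to G'$ between such groups is defined by $f^*q_{G'}=d(f)q_G$. It is multiplicative under composition, and it is positive if $f$ is non-trivial. A representation of $G$ is regarded as a homomorphism into $\SL_n$. For a central simple algebra $D$, let $\SL_r(D)$ denote the kernel of the reduced norm $\Nrd\colon\GL_r(D)\to\Gm$.

\begin{proposition}
\label{SL(D)}
Let $G$ be an absolutely simple simply connected $k$-group other than the split groups $\SL_n$ and $\Sp_{2n}$. There are a finitely generated separable extension $F/k$, a central division $F$-algebra $D$ of prime degree, and a homomorphism $\SL_1(D)\to G_F$ of Dynkin index $1$.
\end{proposition}

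\begin{proof}
We use the description of the classical groups in \cite[Section 26]{KMRT}. First suppose that $G=\SL_1(A)$ for a non-split central simple algebra $A$, and let $p$ be a prime dividing the index of $A$. Take a finite Galois splitting field of $A$. The fixed field of a Sylow $p$-subgroup of the Galois group does not split $A$, and is joined to the splitting field by a tower of extensions of degree $p$. If $F$ is the last field in the tower which does not split $A$, then $A_F=M_r(D)$ for a division algebra $D$ of degree $p$. The inclusion $\SL_1(D)\subset\SL_r(D)$ is a form of $\SL_p\subset\SL_{rp}$, so it has index $1$.

Next suppose that $G$ is a non-split group of type C. Then $G=\Sp(A,\sigma)$ for a non-split algebra $A$ of exponent $2$, and as above we can take $F$ such that $A_F=M_r(D)$ for a quaternion division algebra $D$. The involution $\sigma$ is adjoint to a non-degenerate hermitian form $h$ over $D$, with respect to the canonical involution, such that $h(v,v)\in F$ for all $v$. A vector $v$ with $h(v,v)\ne 0$ spans an orthogonal summand whose isometry group is $\SL_1(D)$. This gives a form of $\Sp_2\subset\Sp_{2r}$, which has index $1$.

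Suppose that $G$ is of outer type A. Over the function field $F_0$ of the variety of Borel subgroups, $G$ is quasi-split and still outer. So it is $\SU(h)$ for an isotropic hermitian form $h$ of dimension $\ge 3$ over a separable quadratic field extension $L/F_0$. After scaling, $h$ contains the orthogonal sum of $\langle 1\rangle$ and a hyperbolic plane, so over $F=F_0(t)$ it contains $\langle 1,-t\rangle$. We have $\SU(\langle 1,-t\rangle)=\SL_1(D)$ for the cyclic algebra $D=(L(t)/F,t)$, which is a division algebra since $t$ is not a norm from $L(t)$. The inclusion into $G_F$ is a form of $\SL_2\subset\SL_r$, which has index $1$.

In the remaining cases, we split $G$ by a finite separable extension $k'/k$. Then $G$ contains the split group $\mathrm{G}_2$ with index $1$, by the standard inclusions
$$\mathrm{G}_2\subset\Spin_7\subset\Spin_8\subset\cdots,\qquad\Spin_9\subset\mathrm{F}_4\subset\mathrm{E}_6\subset\mathrm{E}_7\subset\mathrm{E}_8.$$
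Let $D$ be a quaternion division algebra over $F=k'(s,t)$. The Cayley--Dickson double $O=D\oplus D\epsilon$ with $\epsilon^2=1$ is the split octonion algebra, and $g\in\SL_1(D)$ acts on it by the automorphism $u+v\epsilon\mapsto u+(gv)\epsilon$ \cite[Section 2.1]{SV}. As a representation of $\mathrm{G}_2$, the algebra $O$ has index $2$. As a representation of $\SL_1(D)$, it is geometrically the sum of a trivial representation and two standard ones, so it again has index $2$. Thus $\SL_1(D)\to\mathrm{G}_2$ has index $1$.
\end{proof}

\section{Approximations of $BH$}

Let $H$ be a semisimple group over a field $F$. By \cite[Remark 1.4]{To}, for each $m$ there is an invariant open set $U'$ in a representation of $H$, with complement of codimension $>m$, which is an $H$-torsor over a smooth quasi-projective variety $X'$. By \cite{J}, there is an affine variety $X$ which is a torsor under a vector bundle over $X'$. We put $U=U'\times_{X'}X$ and call the $H$-torsor $U\to X$ an $m$-approximation for $H$. The variety $X$ is smooth, affine and geometrically integral. Let $R(H)$ be the Grothendieck ring of representations of $H$ over $F$. Homotopy invariance and the localization sequences for equivariant $K$-theory and equivariant Chow groups give the following.

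\begin{proposition}
[Thomason \cite{Th}, and Edidin and Graham \cite{EG}]
\label{approx}
Let $U\to X$ be an $m$-approximation for $H$, and let a semisimple group $H'$ act on $U$ through a homomorphism $H'\to H$. Then:
\begin{enumerate}
\item the map $R(H')\to K_0^{H'}(U)$ is surjective;
\item the map $\CH^j_{H'}(\Spec F)\to\CH^j_{H'}(U)$ is bijective for $j\le m$.
\end{enumerate}
\end{proposition}

We fix notation for $\SL_N$. The character group of its diagonal torus is
$$\widehat{T}=\Z\{x_1,\ldots,x_N\}/(x_1+\cdots+x_N).$$
The ring $R(\SL_N)=\Z[\widehat{T}]^{\Sigma_N}$ is generated by the exterior powers $\Lambda^i$ of the standard representation. We have $\CH^*_{\SL_N}(\Spec F)=\Z[c_2,\ldots,c_N]\subset\Sym(\widehat{T})$, where $c_j$ is the $j$-th elementary symmetric polynomial in $x_1,\ldots,x_N$. For $V=\sum_\lambda n_\lambda e^\lambda\in R(\SL_N)$, the total Chern class and the Chern character are
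$$c(V)=\prod_\lambda(1+\lambda)^{n_\lambda},\qquad\ch_j(V)=\frac{1}{j!}\sum_\lambda n_\lambda\lambda^j.$$
Since $c_1(V)=0$, the class $c_2(V)$ is additive in $V$. We write $c_2(V)=d(V)c_2$, which agrees with the Dynkin index when $V$ is a representation.

Suppose that $p\mid N$. We say that $V$ has weight $b\in\Z/p$ if every $\lambda$ with $n_\lambda\ne 0$ restricts to $\zeta\mapsto\zeta^b$ on the central subgroup $\mu_p$. The cocharacter
\begin{equation}
\label{nu}
\nu=(1,\ldots,1,1-N)
\end{equation}
restricts to the inclusion of this subgroup, so the condition means that $\lambda(\nu)\equiv b\bmod p$ for all such $\lambda$.

\begin{corollary}
\label{virtual}
Let $\SL_N$ act on $U$ as in Proposition \ref{approx}, and let $W$ be an equivariant vector bundle of rank $n$ on $U$. The class of $W$ is the image of some $V\in R(\SL_N)$ of rank $n$ such that $c_j(V)=0$ for $n<j\le m$. If $\mu_p$ acts trivially on $U$ and by $\zeta\mapsto\zeta^b$ on $W$, then $V$ can be chosen to have weight $b$.
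\end{corollary}

\begin{proof}
The first statement follows from Proposition \ref{approx}, since $c_j(W)=0$ for $j>n$. If $\mu_p$ acts trivially on $U$, then $R(\SL_N)\to K_0^{\SL_N}(U)$ preserves the gradings by the characters of $\mu_p$, which implies the second.
\end{proof}

\section{Steenrod operations and purity}

Let $\cP$ denote the total Steenrod operation on a polynomial ring over $\Fp$, that is, the ring endomorphism with $\cP x=x+x^p$ for all linear forms $x$. We use it only on polynomials, so the characteristic of the base field plays no role.

\begin{lemma}
[Serre {\cite[Section 2]{S}}]
\label{Serre}
If $I\subset\Fp[z_1,\ldots,z_r]$ is a homogeneous ideal with $\cP I\subset I$, then its zero set over the algebraic closure is a union of linear subspaces defined over $\Fp$. In particular, a non-zero homogeneous polynomial $f$ of positive degree which divides $\cP f$ is a product of linear forms over $\Fp$.
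\end{lemma}

\begin{proposition}
\label{Steenrod}
Let $N\ge 5$ and $0<n<N$. If $V\in R(\SL_N)$ satisfies $c_j(V)=0$ for $n<j\le pn$, then $c_n(V)=0$ in $\Sym(\widehat{T})\otimes\Fp$.
\end{proposition}

\begin{proof}
We work mod $p$. Adding a large power of $p$ to the multiplicities $n_\lambda$ does not change $c_j(V)$ for $j\le pn$. So there are linear forms $\lambda_1,\ldots,\lambda_r$ with $r\ge pn$, some possibly zero, such that $c_j(V)=e_j(\lambda_1,\ldots,\lambda_r)$ for $j\le pn$, where $e_j$ is the elementary symmetric polynomial. The symmetric polynomial $e_n(z_1+z_1^p,\ldots,z_r+z_r^p)$ has degree $pn$ and vanishes when $z_n=\cdots=z_r=0$, so it belongs to the ideal $(e_n,\ldots,e_{pn})$. Hence $c_n(V)$ divides $\cP c_n(V)$.

Suppose that $c_n(V)\ne 0$. By Lemma \ref{Serre}, it is a product of $n$ non-zero linear forms, and $\Sigma_N$ permutes the lines that they span. The alternating group has no non-trivial action on fewer than $N$ points and no non-trivial character, so it fixes each of these forms. Represent one of them by $\lambda\in\Fp^N$. For every $3$-cycle $g$, the vector $g\lambda-\lambda$ is a multiple of $(1,\ldots,1)$ and has a zero coordinate, so it is zero. Then $\lambda$ itself is a multiple of $(1,\ldots,1)$ and represents the zero form, a contradiction.
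\end{proof}

In the rest of this section, $N$ is divisible by $p$ but not by $p^2$, and $U\to X$ is an $m$-approximation for $H=\SL_N/\mu_p$. Let $K$ be the function field of $X$. By a twisted bundle of weight $b$ over an $X$-scheme $Z$, we mean an $\SL_N$-equivariant vector bundle on $U\times_XZ$ on which $\mu_p$ acts by $\zeta\mapsto\zeta^b$. Twisted bundles of weight $0$ are vector bundles on $Z$ by descent, and a representation of weight $b$ defines a twisted bundle of weight $b$.

For $0<b<p$, let $\A_b$ be the Azumaya algebra $\End(\Lambda^b)$ on $X$. By Morita theory, $W\mapsto\Hom(\Lambda^b,W)$ is an equivalence from twisted bundles of weight $b$ to right $\A_b$-modules which are vector bundles. If $W$ is a non-zero twisted bundle of weight $b$, then $\End(W)$ is Brauer equivalent to $\A_b$, since $\End(W)\otimes\A_b^{\mathrm{op}}=\End(\Hom(\Lambda^b,W))$.

\begin{corollary}
\label{Azumaya}
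Let $N\ge 5$, $0<n<N$, $m\ge pn$ and $0<b<p$. There is no Azumaya algebra of degree $n$ on $X$ which is Brauer equivalent to $\A_b$ over $K$.
\end{corollary}

\begin{proof}
Let $\mathcal{B}$ be such an algebra. The Brauer group of $X$ injects into that of $K$ \cite{G2}, so $\A_b^{\mathrm{op}}\otimes\mathcal{B}\cong\End(M)$ for a vector bundle $M$ of rank $n\binom{N}{b}$. Then $M$ is a right $\A_b$-module, and corresponds to a twisted bundle over $X$ of weight $b$ and rank $n$. Take $V$ of weight $b$ for this bundle as in Corollary \ref{virtual}. Evaluating on $z\nu$, where $\nu$ is as in \eqref{nu} and $z$ is a variable, we get
$$c(V)(z\nu)=\prod_\lambda(1+\lambda(\nu)z)^{n_\lambda}\equiv(1+bz)^n\mod p.$$
Hence $c_n(V)(\nu)\equiv b^n\not\equiv 0\bmod p$, which contradicts Proposition \ref{Steenrod}.
\end{proof}

On the other hand, twisted bundles of rank $p$ exist locally. If the rank of a twisted bundle $W$ is divisible by $p$, then $\det W$ has weight $0$, and we call a trivialization of this line bundle a volume form. For $0<b<p$, we have $\binom{N}{b}=pe$ with $e$ prime to $p$. We fix an $\SL_N$-invariant volume form on $\Lambda^b$.

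\begin{lemma}
\label{local}
Let $0<b<p$, and let $R$ be a local ring of $X$. There is a twisted bundle $W$ over $R$ of weight $b$ and rank $p$, with a volume form $\delta$, such that $(W,\delta)^{\oplus e}$ is isomorphic to $\Lambda^b$ with its volume form. For $R=K$, the pair $(W,\delta)$ is unique up to isomorphism.
\end{lemma}

\begin{proof}
Twisted bundles of weight $b$ over $R$ correspond to finitely generated projective modules over $\A_b\otimes R$. This algebra is simple modulo the maximal ideal of $R$, so by Nakayama's lemma, each such module is a direct summand of any other of equal or greater rank. Thus twisted bundles of weight $b$ are determined by their ranks, and the ranks which occur are the multiples of one integer $g$. We have $g\mid pe$. For a prime $l\ne p$, take $j>0$ such that $j\equiv b\bmod p$ and $j$ is divisible by a power of $l$ exceeding $N$. The $j$-th symmetric power of the standard representation has weight $b$ and rank $\binom{j+N-1}{N-1}\equiv 1\bmod l$. Hence $g\mid p$, so there are $W$ of rank $p$ and an isomorphism $\theta\colon W^{\oplus e}\to\Lambda^b$.

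Choose a volume form $\delta$ on $W$. Then $\theta$ takes $\delta^{\otimes e}$ to $u$ times the fixed form for some $u\in R^\times$. Replacing $\delta$ by $u^a\delta$, where $1+ae\equiv 0\bmod p$, we may assume that $u=v^p$ for some $v\in R^\times$. Multiplying $\theta$ by $v^{-1}$ on the first summand, we get $u=1$.

If $(W,\delta)$ and $(W,c\delta)$ both have the required property over $K$, then $c^e$ is a reduced norm of $M_e(\End(W))$, hence of $\End(W)$. So is $c^p$, and therefore so is $c$. Then $W$ has an automorphism of determinant $c$, which proves uniqueness.
\end{proof}

\begin{theorem}
\label{non-sc}
Let $G$ be a split semisimple $F$-group which is not simply connected. Then $G$ has a counterexample $(X,E)$ with $X$ geometrically integral.
\end{theorem}

\begin{proof}
The kernel of the simply connected cover $\widetilde{G}\to G$ is a non-trivial finite diagonalizable group, so it contains $\mu_p$ for some prime $p$. Take $(\SL_p)^s\subset\widetilde{G}$ and $b_1,\ldots,b_s$ as in Lemma \ref{Levi}. Let $\rho\colon\widetilde{G}\to\SL_n$ be an irreducible representation whose highest weight is non-trivial on $\mu_p$. The center acts by scalars, so $\rho$ induces $\bar{\rho}\colon G\to\PGL_n$, and $\mu_p$ acts by $\zeta\mapsto\zeta^b$ for some $0<b<p$. Choose $N>\max\{n,4\}$ divisible by $p$ but not by $p^2$, and let $U\to X$ be a $pn$-approximation for $H=\SL_N/\mu_p$.

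Let $R$ be a local ring of $X$, and take pairs $(W_i,\delta_i)$ of weight $b_i$ as in Lemma \ref{local}. Their frames of volume one form an $\SL_N$-equivariant $(\SL_p)^s$-torsor over $U\times_X\Spec R$. Let $\widetilde{E}_R$ be the induced $\widetilde{G}$-torsor. An element $\zeta$ of $\mu_p\subset\SL_N$ acts on it as the element $\zeta$ of $\mu_p\subset\widetilde{G}$. So the induced $G$-torsor is $H$-equivariant, and descends to a $G$-torsor $E_R$ over $R$. By the uniqueness in Lemma \ref{local}, the generic fiber of $E_R$ is isomorphic to $E=E_K$. Thus $E$ extends over every local ring of $X$.

The bundle $\rho_*\widetilde{E}_K$ is a twisted bundle of weight $b$, so the algebra $\bar{\rho}_*E=\End(\rho_*\widetilde{E}_K)$ is Brauer equivalent to $\A_b$ over $K$. If $E$ extended to a torsor $E'$ over $X$, then the Azumaya algebra $\bar{\rho}_*E'$ would contradict Corollary \ref{Azumaya}.
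\end{proof}

\section{Chern characters}

For simply connected groups, we need divisibility by higher powers of $p$, which Proposition \ref{Steenrod} does not see. Put $s_j=x_1^j+\cdots+x_N^j$, so that the invariant subring of $\Sym(\widehat{T})\otimes\Q$ is $\Q[s_2,\ldots,s_N]$. For $V\in R(\SL_N)$, define $a_j(V)\in\Q$ for $2\le j\le N$ by $j!\,\ch_j(V)\equiv a_j(V)s_j$ modulo decomposables. By Newton's formula, we have
\begin{equation}
\label{Newton}
c_j(V)\equiv a_j(V)c_j
\end{equation}
modulo decomposables, and in particular $a_2(V)=d(V)$. Put
$$\phi_V(t)=\sum_{j=2}^Na_j(V)\frac{t^{j-1}}{(j-1)!}\in\Q[t]/(t^N),$$
and let $\Gamma$ be the subring of $\Q[t]/(t^N)$ generated by $y=e^t-1$. It is a lattice with basis $1,y,\ldots,y^{N-1}$.

In topological terms, $\phi_V$ is the reduced Chern character of the restriction of $V$ to $\Sigma A\subset B\SU(N)$, where $A=\Sigma\mathbb{C}P^{N-1}$ is the homology generating subcomplex of $\SU(N)$. This is the quantity used in \cite[Section 7]{HKMO} for the exceptional groups. The description makes the next lemma evident, but we also give a direct proof.

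\begin{lemma}
\label{lattice}
For every $V\in R(\SL_N)$, we have $\phi_V\in\Gamma$.
\end{lemma}

\begin{proof}
The map $V\mapsto\phi_V$ is additive, and $\phi_{VV'}=(\rank V)\phi_{V'}+(\rank V')\phi_V$. So it suffices to consider the exterior powers. For $h(x)=\log\frac{1+ze^x}{1+z}\in\Q[[z,x]]$, we have
$$\sum_i\ch(\Lambda^i)z^i=\prod_{l=1}^N(1+ze^{x_l})=(1+z)^N\exp\Bigl(\sum_{j\ge 2}h^{(j)}(0)\frac{s_j}{j!}\Bigr).$$
Taking the part which is linear in $s_2,\ldots,s_N$ in degrees $\le N$, we get
$$\sum_i\phi_{\Lambda^i}(t)z^i=(1+z)^N(h'(t)-h'(0))=(1+z)^N\Bigl(\frac{ze^t}{1+ze^t}-\frac{z}{1+z}\Bigr).$$
Each coefficient of this power series in $z$ is an integral polynomial in $e^t$.
\end{proof}

Let $M_r$ be the least common multiple of $1,\ldots,r$. The following argument with Adams operations is of a kind familiar from the study of maps between classifying spaces (cf.\ \cite{H}).

\begin{proposition}
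\label{divisible}
Let $2\le n<N$. If $V\in R(\SL_N)$ satisfies $c_j(V)=0$ for $n<j\le N$, then $M_{N-1}$ divides $M_{n-1}d(V)$.
\end{proposition}

\begin{proof}
By \eqref{Newton}, $g(z)=\phi_V(zt)$ is a polynomial in $z$ of degree $<n$, and $g'(0)=d(V)t$. For an integer $i\ge 0$, the substitution $t\mapsto it$ takes $y$ to $(1+y)^i-1$, so it preserves $\Gamma$. Hence $g(i)\in\Gamma$ by Lemma \ref{lattice}. For the difference operator $\Delta g(z)=g(z+1)-g(z)$, we have
$$g'(0)=\sum_{l=1}^{n-1}\frac{(-1)^{l-1}}{l}\Delta^lg(0),$$
and therefore $M_{n-1}d(V)t\in\Gamma$. Since $t=\sum_{l=1}^{N-1}(-1)^{l-1}y^l/l$, the integer $M_{n-1}d(V)$ is divisible by every $l$ with $1\le l\le N-1$.
\end{proof}

We also need a special case of Merkurjev's calculation of Dynkin indices in \cite{GMS}, and include a proof. Let $\bar{F}$ be an algebraic closure of $F$.

\begin{lemma}
\label{index}
Let $D$ be a central division $F$-algebra of prime degree $p$. The Dynkin index of every representation of $\SL_1(D)$ over $F$ is divisible by $p$.
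\end{lemma}

\begin{proof}
By additivity, we may assume that the representation is irreducible. By Tits \cite{Ti}, it becomes $V^{\oplus r}$ over $\bar{F}$, where $V$ is an irreducible representation of $\SL_p$ of some weight $b$ and $r$ is the index of $D^{\otimes b}$. If $b\ne 0$, then $r=p$ and we are done. If $b=0$, then $\lambda(\nu)$ is divisible by $p$ for every $\lambda$ occurring in $V$, where $\nu$ is as in \eqref{nu} with $N=p$. So $p^2$ divides
$$c_2(V)(\nu)=d(V)c_2(\nu)=-d(V)\frac{p(p-1)}{2},$$
implying $p\mid d(V)$.
\end{proof}

\section{Representations and purity}

We first show that the generic fiber of a torsor controls the second Chern classes of the associated vector bundles. For a smooth variety $Z$, let $H^4(Z,\Z(2))$ denote \'etale motivic cohomology of weight two.

\begin{theorem}
[Kahn \cite{K}, and Esnault, Kahn, Levine, and Viehweg \cite{EKLV}]
\label{motivic}
Let $G$ be an absolutely simple simply connected group over a field $F$, and let $Z$ be a smooth $F$-variety.
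\begin{enumerate}
\item The cycle map identifies $\CH^2(Z)$ with the kernel of the restriction map $H^4(Z,\Z(2))\to H^4(F(Z),\Z(2))$.
\item Every $G$-torsor $E$ over $Z$ has a characteristic class $r(E)\in H^4(Z,\Z(2))$, natural under pullback, such that $c_2(\rho_*E)=d(\rho)r(E)$ for every representation $\rho$ of $G$.
\end{enumerate}
\end{theorem}

Part (1) is contained in \cite[Theorem 1.1]{K}. Part (2) expresses that the reduced part of $H^4(BG,\Z(2))$ is infinite cyclic, with generator $c_2$ for $\SL_n$, and that a homomorphism acts on it by its Dynkin index. For this, see \cite[Appendix B]{EKLV} and also \cite[Section 3]{M}. Up to sign, the generic value of $r(E)$ is the Rost invariant.

\begin{corollary}
\label{c_2}
In the situation of Theorem \ref{motivic}, if $G$-torsors $E_1,E_2$ over $Z$ have isomorphic generic fibers, then $c_2(\rho_*E_2)-c_2(\rho_*E_1)\in d(\rho)\CH^2(Z)$.
\end{corollary}

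\begin{proof}
The torsors are isomorphic over a dense open set, so $r(E_2)-r(E_1)\in\CH^2(Z)$ by (1). Multiplying by $d(\rho)$ and using (2), we get the assertion.
\end{proof}

Let $D$ be a central division $F$-algebra of prime degree $p$. Put $N=pq$, $H=\SL_q(D)$ and $S=\SL_1(D)$, and embed $S$ in $H$ by $g\mapsto\mathrm{diag}(g,1,\ldots,1)$. Over $\bar{F}$, this is the standard inclusion $\SL_p\subset\SL_N$.

\begin{lemma}
\label{H^1}
For a local $F$-algebra $R$, the map $H^1(R,S)\to H^1(R,H)$ is surjective. It is bijective if $R$ is a field.
\end{lemma}

\begin{proof}
Put $D_R=D\otimes_FR$. As in the proof of Lemma \ref{local}, finitely generated projective $D_R$-modules are determined by their ranks, so $H^1(R,\GL_q(D))$ is a point for all $q$. The exact sequence of the reduced norm then identifies our map with the projection
$$R^\times/\Nrd(D_R^\times)\to R^\times/\Nrd(\GL_q(D_R)).$$
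When $R$ is a field, $D_R$ and $M_q(D_R)$ have the same reduced norms.
\end{proof}

Let $U\to X$ be an $N$-approximation for $H$. Then $Y=U/S$ is a smooth affine variety with a surjection $\pi\colon Y\to X$. By Proposition \ref{approx}, we have
$$\CH^2(X_{\bar{F}})=\Z c_2,\qquad\CH^2(Y_{\bar{F}})=\Z c_2,\qquad\pi^*(c_2)=c_2.$$

\begin{lemma}
\label{CH^2}
The image of $\CH^2(Y)\to\CH^2(Y_{\bar{F}})$ is contained in $p\Z c_2$.
\end{lemma}

\begin{proof}
The class of a subvariety $Z\subset Y$ of codimension two is $-c_2(\cO_Z)$ \cite[Section 15.3]{F}. By Proposition \ref{approx}, the class of $\cO_Z$ in $K_0(Y)=K_0^S(U)$ is the difference of two representations $\sigma,\sigma'$ of $S$ over $F$. Then $c_2(\cO_Z)$ becomes $(d(\sigma)-d(\sigma'))c_2$ over $\bar{F}$, and Lemma \ref{index} applies.
\end{proof}

\begin{theorem}
\label{sc}
Let $G$ be an absolutely simple simply connected $F$-group with a homomorphism $f\colon S=\SL_1(D)\to G$ of Dynkin index $1$. Then $G$ has a counterexample $(X,E)$ with $X$ geometrically integral.
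\end{theorem}

\begin{proof}
Fix a faithful representation $\rho\colon G\to\SL_n$ over $F$. Choose $N=pq>pn\,d(\rho)$, take $U,X,Y$ as above, and put $K=F(X)$. By Lemma \ref{H^1}, the generic fiber of the $H$-torsor $U\to X$ is induced from an $S$-torsor $P$ over $K$, which is unique up to isomorphism. Over a local ring of $X$, the torsor $U$ is also induced from an $S$-torsor, whose generic fiber must then be $P$. Thus $E=f_*P$ extends over every local ring of $X$.

Suppose that $E$ extends to a $G$-torsor $E'$ over $X$. Applying Corollary \ref{virtual} to the vector bundle $\rho_*E'$ over $\bar{F}$, we get $V\in R(\SL_N)$ with $c_j(V)=0$ for $n<j\le N$. So by Proposition \ref{divisible}, there is an integer $a$ such that
\begin{equation}
\label{upper}
c_2(\rho_*E')=ac_2\in\CH^2(X_{\bar{F}})\quad\text{and}\quad M_{N-1}\mid M_{n-1}a.
\end{equation}

We calculate $a$ in a second way on $Y$. The $S$-torsor $U\to Y$ induces the pullback of the $H$-torsor $U\to X$ by $\pi$, so its generic fiber is $P_{F(Y)}$ by Lemma \ref{H^1}. Hence the $G$-torsors $E_1=f_*U$ and $E_2=\pi^*E'$ over $Y$ have isomorphic generic fibers. Over $\bar{F}$, we have $c_2(\rho_*E_2)=ac_2$ and $c_2(\rho_*E_1)=d(\rho\circ f)c_2=d(\rho)c_2$. Then by Corollary \ref{c_2} and Lemma \ref{CH^2}, we obtain
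\begin{equation}
\label{lower}
a=d(\rho)(1+pu)\quad\text{for some }u\in\Z.
\end{equation}

Let $p^v$ be the largest power of $p$ dividing $M_{n-1}d(\rho)$. The $p$-part of $M_{n-1}$ is less than $n$, so $p^{v+1}\le pn\,d(\rho)<N$, and $p^{v+1}$ divides $M_{N-1}$. Thus $p^{v+1}$ divides $M_{n-1}a$ by \eqref{upper}, which contradicts \eqref{lower}.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{main}]
If $G$ is not simply connected, split it by a finite separable extension and apply Theorem \ref{non-sc} and Lemma \ref{spread}. If $G$ is simply connected, it is a product of Weil restrictions $R_{k_i/k}G_i$, where $k_i/k$ is finite separable and $G_i$ is absolutely simple and simply connected. If every $G_i$ were a split group $\SL_n$ or $\Sp_{2n}$, then $G$ would be special by Shapiro's lemma. So Proposition \ref{SL(D)} applies to some $G_i$, and by Theorem \ref{sc}, this $G_i$ has a counterexample over a finitely generated separable extension $F$ of $k_i$. Since $(G_i)_F$ is a direct factor of $G_F$, Lemma \ref{spread} gives a counterexample for $G$. When $G$ is split, the only extension used is $k(s,t)$, so the variety is geometrically integral.
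\end{proof}

\end{document}
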